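\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Non-Uniqueness for the Critical Quasi-Geostrophic Equation]
{Non-Uniqueness for the Critical Quasi-Geostrophic Equation with Bounded Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent
We show that the critically dissipative surface quasi-geostrophic equation, without external force, has infinitely many classical solutions of finite energy for certain bounded initial values with compact support. Section 1 contains the statement and its relation to earlier work, and Section 2 the proof. Consequences for well-posedness in Sobolev and Besov spaces are drawn in Section 3.

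\section{The Result}
Let $\Lambda=(-\Delta)^{1/2}$ on $\RR^2$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $R^\perp=\nabla^\perp\Lambda^{-1}$. We study the problem
\begin{equation}\label{sqg}
\partial_t\theta+R^\perp\theta\cdot\nabla\theta+\Lambda\theta=0,\quad t>0,\; x\in\RR^2,\qquad \theta(0)=\theta_0.
\end{equation}
It is invariant under $\theta(t,x)\mapsto\theta(\lambda t,\lambda x)$, so $L_\infty$ is a critical space. We write $\|\cdot\|$ for Hilbert space norms, in particular that of $L_2$, and for the corresponding operator norms, and we put $H^\infty=\bigcap_kH^k(\RR^2)$. A solution of \eqref{sqg} is called {\em regular} if
$$\theta\in C([0,\infty);L_2)\cap C^\infty((0,\infty);H^\infty).$$
Regular solutions are classical for $t>0$ and satisfy the energy equality
$$\|\theta(t)\|^2+2\int_0^t\|\Lambda^{1/2}\theta(s)\|^2\,ds=\|\theta_0\|^2,\quad t\geq0.$$
From the theory of \eqref{sqg} we need only the following known fact.

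\medskip

\noindent
{\bf (G)} For $\theta_0\in H^\infty$ there is a unique solution $\theta\in C^\infty([0,\infty);H^\infty)$, and $\|\theta(t)\|_{L_\infty}$ is nonincreasing.

\medskip

\noindent
Global regularity is due to Kiselev, Nazarov and Volberg \cite{KNV07} and to Caffarelli and Vasseur \cite{CaVa10}. See Dong and Du \cite{DoDu08} for Sobolev data in the whole plane, and \cite{CoCo04} for the maximum principle. Our initial values depend on two parameters $\kappa,\beta>0$.

\medskip

\noindent
{\bf (D)} The real function $\theta_0$ is radial, compactly supported and smooth on $\RR^2\setminus\{0\}$, and there is $c_0\in\RR$ such that
$$\theta_0(x)=c_0+\kappa\beta\cos(\beta\log|x|)\quad\mbox{near } x=0.$$

\begin{remark}\mbox{}
\begin{enumerate}
\item Such a function is bounded and has a single point of discontinuity. It may be chosen nonnegative.
\item The nonlinear term in \eqref{sqg} vanishes on radial functions. Hence $\bar\theta(t):=e^{-t\Lambda}\theta_0$ is a regular solution, and it is the only radial one.
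\end{enumerate}
\end{remark}

\begin{theorem}\label{main}
There is $\kappa_0>0$, and for each $\kappa\geq\kappa_0$ there is $\beta_0(\kappa)\geq20$, with the following property. If $\beta\geq\beta_0(\kappa)$ and $\theta_0$ satisfies {\bf (D)}, then \eqref{sqg} has a family of pairwise distinct regular solutions $\theta^\varepsilon$, $0\leq\varepsilon\leq\varepsilon_0$, where $\varepsilon_0>0$ and $\theta^0=\bar\theta$. They satisfy $\|\theta^\varepsilon(t)\|_{L_\infty}\leq\|\theta_0\|_{L_\infty}$ for all $t\geq0$, and
\begin{equation}\label{contact}
\|\Lambda^k(\theta^\varepsilon(t)-\bar\theta(t))\|\leq C_k\,t^{\beta/10-k},\quad 0<t\leq1,\; k\in\NN_0.
\end{equation}
\end{theorem}

\noindent
Weak solutions of \eqref{sqg} exist for all $\theta_0\in L_2$ by Resnick \cite{Res95}, and \cite{CaVa10} provides solutions which are smooth for $t>0$. Well-posedness for large data is known in $H^1$ and in the critical Besov spaces $B^{2/p}_{pq}$ with $2\leq p<\infty$, $q<\infty$, see \cite{CMZ07,DoDu08,Miu06}. To our knowledge, uniqueness for large bounded data has remained open. Albritton and Bradshaw \cite{AlBr22} constructed self-similar solutions for large data, proved uniqueness for small ones, and suggested that uniqueness might fail through symmetry breaking. Theorem \ref{main} shows that symmetry breaking does occur, for data which are discretely self-similar near the origin.

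The non-uniqueness results for \eqref{sqg} known to us are of two kinds. Convex integration gives solutions of negative regularity, outside the energy class, see Buckmaster, Shkoller and Vicol \cite{BSV19}. The method of Vishik \cite{Vis18} and of Albritton, Bru\'e and Colombo \cite{ABC22} was carried over to the quasi-geostrophic equation in \cite{CFMS25,MeSo26}, but it needs an external force to sustain an unstable vortex. For the unforced Navier-Stokes equations with critical data we refer to Coiculescu and Palasek \cite{CoPa25} and to the computer-assisted work \cite{HWY25}.

We follow the scenario of Jia and \v{S}ver\'ak \cite{JiSv15}, in which instability in similarity variables produces a second solution, and we use a radial background as in \cite{Vis18}. The main task is to prove instability without a force. For large $\beta$, the solution $\bar\theta$ looks locally like a sinusoidal shear flow. Such flows are unstable, see Meshalkin and Sinai \cite{MeSi61} and, for the present equation, Friedlander and Shvydkoy \cite{FrSh05}. However, each ring of the flow is soon destroyed by dissipation, so a disturbance survives only if it is passed on to the next ring. This resembles the distinction between convective and absolute instability \cite{HuMo90}. We decide the matter by computing a regularized trace of the monodromy operator as $\beta\to\infty$, in the manner of Szeg\H{o}'s limit theorem. The result is exponentially large in $\kappa$, whereas in the absence of unstable eigenvalues it would be at most quadratic.

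\section{Proof of the Main Result}

\subsection{A trace formula}
Let $H$ be a separable complex Hilbert space, and let $\HS$ denote the class of Hilbert-Schmidt operators. Suppose that $S$ is unitary, that $E_0(s,s')$, $0\leq s'\leq s\leq1$, is a strongly continuous evolution family of contractions, and that $V\in C([0,1];\HS)$ satisfies $\|V(s)\|_{\HS}\leq h$. Let $E_V$ be the evolution family obtained by adding $V(s)$ to the generator. Then $M:=SE_V(1,0)$ is the sum of the Dyson series $\sum_{j\geq0}M_j$, where $M_0=SE_0(1,0)$ and
\begin{equation}\label{dyson}
M_j=\int_{0<s_1<\dots<s_j<1}SE_0(1,s_j)V(s_j)E_0(s_j,s_{j-1})\cdots V(s_1)E_0(s_1,0)\,ds.
\end{equation}
For $j\geq2$ these operators are of trace class, and we set
$$\Tr M:=\sum_{j\geq2}\tr M_j.$$
The next proof combines perturbation determinants with Jensen's formula, a familiar method for non-selfadjoint eigenvalue problems, cf.\ \cite{DHK09}.

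\begin{lemma}\label{trace}
The spectrum of $M$ in $\{|z|>2\}$ consists of finitely many eigenvalues $z_i$. There are integers $n_i\geq1$ such that, with an absolute constant $C$,
$$\Big|\Tr M-\sum_in_iz_i\Big|\leq Ch^2.$$
\end{lemma}

\begin{proof}
For $f\in L_2((0,1);H)$ and $x\in H$ put
\begin{gather*}
(K_0f)(s)=V(s)\int_0^sE_0(s,s')f(s')\,ds',\\
(B_1x)(s)=V(s)E_0(s,0)x,\qquad B_2f=S\int_0^1E_0(1,s)f(s)\,ds.
\end{gather*}
Then $\|K_0\|_{\HS},\|B_1\|_{\HS}\leq h$ and $\|B_2\|\leq1$. The Volterra operator $K_0$ is quasinilpotent, and $M_{j+1}=B_2K_0^jB_1$ for $j\geq0$. For $|\zeta|<1$ define
$$K(\zeta)=K_0+\zeta B_1(1-\zeta M_0)^{-1}B_2,\qquad d(\zeta)={\det}_2(1-K(\zeta)).$$
We use the standard properties of the regularized determinant, see \cite[Chapter 9]{Sim05}. The function $d$ is holomorphic and vanishes exactly where $1-K$ is not invertible. Moreover $\log|d|\leq\frac12\|K\|_{\HS}^2$, and $d'/d=-\tr((1-K)^{-1}KK')$ where $d\neq0$. In our case this gives
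\begin{equation}\label{det}
d(0)=1,\quad d'(0)=-\sum_{j\geq1}\tr(K_0^jB_1B_2)=-\Tr M,\quad \log|d(\zeta)|\leq\frac{h^2}{2(1-|\zeta|)^2}.
\end{equation}
Since $1-XY$ is invertible if and only if $1-YX$ is, $1-K(\zeta)$ is invertible if and only if
$$1-\zeta(1-\zeta M_0)^{-1}B_2(1-K_0)^{-1}B_1=(1-\zeta M_0)^{-1}(1-\zeta M)$$
is. This operator is a compact perturbation of the identity. So the spectrum of $M$ in $\{|z|>1\}$ consists of eigenvalues, which are the reciprocals of the zeros of $d$.

Let $\zeta_i=1/z_i$ be the zeros in $\{|\zeta|<1/2\}$, and $n_i$ their orders. Jensen's formula on the circle of radius $3/4$ and \eqref{det} yield $\sum n_i\leq Ch^2$. The Poisson-Jensen formula on the circle of radius $1/2$, differentiated at $0$, reads
$$d'(0)=\frac2\pi\int_0^{2\pi}\log|d(\tfrac12e^{i\phi})|\,e^{-i\phi}\,d\phi-\sum_in_i\Big(\frac1{\zeta_i}-4\bar\zeta_i\Big).$$
The mean of $\log|d|$ over this circle is nonnegative, hence the integral of its absolute value is at most twice that of $\log^+|d|$, which is at most $Ch^2$. The assertion follows.
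\end{proof}

\subsection{The sinusoidal shear flow}
Fix $\ell=\sqrt{35}/6$ and put $G(\xi)=(\ell^2+\xi^2)^{-1/2}$. For $|\eta|\leq1/2$ we define operators on $l_2(\ZZ)$ by
$$(Jg)_n=\tfrac12(g_{n-1}-g_{n+1}),\qquad (G_\eta g)_n=G(n+\eta)g_n,\qquad L_\eta=J(1-G_\eta).$$
The operator $J$ is real and skew-adjoint, and $\|G_\eta\|_{\HS}\leq C$. For $\tau\geq0$, the operator $M=e^{\tau L_\eta}$ is of the form considered above, with $S=1$, $E_0(s,s')=e^{\tau(s-s')J}$ and $V=-\tau JG_\eta$. We denote the corresponding number $\Tr M$ by $Z_\eta(\tau)$.

\begin{lemma}\label{shear}
There are $\mu_0,C>0$ such that
$$\Re\big(e^{2\pi i\eta}Z_\eta(\tau)\big)\geq-C\tau^2,\quad |\eta|\leq1/2,\;\tau\geq0.$$
If $|\eta|\leq1/12$ and $\mu_0\tau\geq1$, the left hand side is at least $\frac12e^{\mu_0\tau}-C\tau^2$.
\end{lemma}

\begin{proof}
The entries of the diagonal operator $\rho=1-G_\eta$ satisfy $0<c\leq\rho_n\leq1$ for $n\neq0$, while $\rho_0<0$ if and only if $|\eta|<1/6$. As $L_\eta-J$ is compact, the spectrum of $L_\eta$ in $\{\Re\mu>0\}$ consists of eigenvalues.

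We claim that these are real and occur only if $|\eta|<1/6$. The operator $L_\eta$ is skew-symmetric for the Hermitian form $[f,g]=(\rho f|g)$. Therefore $[f,g]=0$ for any two eigenvectors whose eigenvalues have positive real part. Let $L_\eta g=\mu g$ with $g\neq0$ and $\Re\mu>0$. If $\rho_0\geq0$, then $[g,g]=0$ forces $\rho g=0$ and $\mu=0$, a contradiction. If $\mu\notin\RR$, the form vanishes on the two-dimensional span of $g$ and $\bar g$. This span contains some $f\neq0$ with $f_0=0$, and then $[f,f]>0$, again a contradiction.

Next we find an eigenvalue $\mu\geq\mu_0$ for $|\eta|\leq1/12$. Let $J'$ be the compression of $J$ to $l_2(\ZZ\setminus\{0\})$, and let $e_0$ be the unit vector at $n=0$. For $\mu>0$ the coercive equation
\begin{equation}\label{schur}
(\mu\rho^{-1}-J')f=Je_0
\end{equation}
has a unique solution $f\in l_2(\ZZ\setminus\{0\})$. It is real and depends continuously on $\mu$. The vector $g=\rho^{-1}(e_0+f)$ satisfies all components of $L_\eta g=\mu g$ with $n\neq0$. By \eqref{schur} we have $(Jf|e_0)=-(f|Je_0)=-\mu(\rho^{-1}f|f)$, so the remaining component is equivalent to
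\begin{equation}\label{disp}
(\rho^{-1}f|f)=1/|\rho_0|.
\end{equation}
The right hand side is positive and bounded for $|\eta|\leq1/12$. The left hand side tends to $0$ as $\mu\to\infty$, and it tends to $\infty$ as $\mu\to0$, uniformly in $\eta$. Otherwise a weak limit $f\in l_2$ would solve $-J'f=Je_0$, which gives $f_{2n}=1$ for all $n\neq0$. Hence \eqref{disp} has a root $\mu\geq\mu_0$, with $\mu_0>0$ independent of $\eta$.

By Lemma \ref{trace} and the spectral mapping theorem for bounded operators, $Z_\eta(\tau)$ differs by at most $C\tau^2$ from a nonnegative number. This number is zero for $|\eta|\geq1/6$, and it is at least $e^{\mu_0\tau}$ if $|\eta|\leq1/12$ and $\mu_0\tau\geq1$. It remains to note that $\cos(2\pi\eta)\geq1/2$ for $|\eta|\leq1/6$.
\end{proof}

\subsection{The self-similar solution}
Let $(r,\phi)$ be polar coordinates and $e_\phi=x^\perp/|x|$. For $m\in\NN_0$ and $1-m<\Re a<2$ we have
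\begin{equation}\label{mellin}
\Lambda^{-1}(r^{-a}e^{im\phi})=c_m(a)r^{1-a}e^{im\phi},\quad
c_m(a)=\frac{\Gamma(\frac{m+a-1}2)\,\Gamma(\frac{m+2-a}2)}{2\,\Gamma(\frac{m+a}2)\,\Gamma(\frac{m+3-a}2)}.
\end{equation}
Here $\Lambda^{-1}$ is convolution with $1/(2\pi|x|)$, the angular integration being carried out first. For $1<\Re a<2$ this follows from the Fourier transform of homogeneous functions \cite[Section IV.4]{StWe71}, and it extends by analyticity. We also recall that
\begin{equation}\label{stirling}
\Gamma(z)/\Gamma(z+\tfrac12)=z^{-1/2}(1+O(|z|^{-1})),\quad \Re z\geq0,\;|z|\geq1.
\end{equation}

From now on let $\beta\geq20$, and put
$$A=\kappa\beta,\qquad \lambda=e^{2\pi/\beta}\in(1,2),\qquad \Theta_0=A\cos(\beta\log r).$$
We first determine the velocity of $\Theta_0$. Let $\psi_n=\psi(\cdot/n)$, where $\psi\in C_c^\infty(\RR^2)$ is radial and equals $1$ near $0$. The mean of the Riesz kernel at $x-z$ over a large circle $|z|=const$ is $O(|x||z|^{-3})$. Hence, for $x\neq0$, the limit of $R^\perp(\psi_nr^{-a})(x)$ exists and is holomorphic in the strip $-1<\Re a<2$. By \eqref{mellin} and analytic continuation it equals $(1-a)c_0(a)r^{-a}e_\phi$. Taking $a=-i\beta$ we obtain
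$$R^\perp(\psi_n\Theta_0)\to U_0:=A\Re(\gamma_\beta r^{i\beta})\,e_\phi,\qquad
\gamma_\beta=-\frac{\Gamma(\frac{1-i\beta}2)\,\Gamma(\frac{2+i\beta}2)}{\Gamma(\frac{-i\beta}2)\,\Gamma(\frac{3+i\beta}2)}.$$
By \eqref{stirling}, $\gamma_\beta\to i$ as $\beta\to\infty$. With the Poisson kernel $P_t(x)=\frac{t}{2\pi}(t^2+|x|^2)^{-3/2}$ we set
$$\Theta(t)=P_t*\Theta_0,\qquad U(t)=P_t*U_0.$$
For $t>0$ these functions are smooth, with bounded derivatives of all orders. The function $\Theta$ is radial, the field $U=U^\phi(t,r)e_\phi$ is divergence free, and both are invariant under $(t,x)\mapsto(\lambda t,\lambda x)$. With an absolute constant $C$,
\begin{equation}\label{bounds}
|\nabla\Theta(t,x)|\leq CA\min\{\beta/r,\,r/\beta\},\qquad |U(t,x)|\leq CA\,r/\beta,\qquad 1\leq t\leq2.
\end{equation}
Indeed, the bound by $\beta/r$ follows from $\int\nabla P_t=0$, $\int|z||\nabla P_t(z)|\,dz\leq C$ and
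$$\big||x-z|^{i\beta}-|x|^{i\beta}\big|\leq4\beta|z|/|x|.$$
Furthermore, if $f$ is homogeneous of degree $i\beta$ and $|f|\leq1$, then $(2+i\beta)f={\rm div}(xf)$. Integration by parts gives $|\nabla^jP_t*f|\leq C(1+r)/\beta$ for $j=0,1,2$. This proves the bounds by $r/\beta$ for $r\geq1$. For $r\leq1$ use in addition that $\nabla\Theta$ and $U$ vanish at $x=0$.

If $\theta_0$ satisfies {\bf (D)}, then $\nabla(\psi_n(\theta_0-\Theta_0))$ is bounded in $W^1_4(\RR^2)$. As $R^\perp$ is bounded on $W^1_4\hookrightarrow L_\infty$, the field $R^\perp\theta_0-U_0$ is Lipschitz. In particular $R^\perp\theta_0$, which decays at infinity, is bounded. Since $\bar u:=R^\perp\bar\theta$ and $U$ vanish at $x=0$, we obtain for all $t>0$
\begin{equation}\label{compare}
\begin{gathered}
|\nabla(\bar\theta-\Theta)(t,x)|\leq C,\qquad |(\bar u-U)(t,x)|\leq C|x|,\\
|\nabla^k\bar\theta(t,x)|+|\nabla^k\bar u(t,x)|\leq C_kt^{-k},
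\end{gathered}
\end{equation}
with constants depending on $\theta_0$.

\subsection{Linear instability}
Consider on a compact time interval the linear equation
\begin{equation}\label{lin}
\partial_tw+v\cdot\nabla w+\Lambda w=-F\cdot R^\perp w,
\end{equation}
where $v,\nabla v,F$ are real and bounded, and ${\rm div}\,v=0$. The operator $v\cdot\nabla$ is skew-symmetric and bounded from $H^{1/2}$ to $H^{-1/2}$. By the variational theory of Lions \cite[Chapter 3]{LiMa72}, each initial value in $L_2$ gives rise to a unique solution in $L_2(H^{1/2})$. It is continuous with values in $L_2$, and
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\|w\|^2+\|\Lambda^{1/2}w\|^2=-\Re(F\cdot R^\perp w|w).
\end{equation}
Let $E(t,s)$ be the evolution family for $v=U$, $F=\nabla\Theta$, and let $Df=\lambda f(\lambda\,\cdot)$, a unitary operator on $L_2(\RR^2)$. We define the {\em monodromy operator} by $\cM=DE(\lambda,1)$. Self-similarity implies
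\begin{equation}\label{power}
\cM^N=D^NE(\lambda^N,1),\quad N\in\NN.
\end{equation}

\begin{proposition}\label{unstable}
If $\kappa\geq\kappa_0$ and $\beta\geq\beta_0(\kappa)$, with $\kappa_0$ and $\beta_0(\kappa)$ sufficiently large, then $\cM$ has an eigenvalue of modulus greater than $2$.
\end{proposition}

\begin{proof}
In this proof $C$ is independent of $\kappa$ and $\beta$, and all limits are taken as $\beta\to\infty$ with $\kappa$ fixed.

\smallskip

\noindent
{\bf (a)} {\em Reduction to the line.} Let $m=\lfloor\ell\beta\rfloor$. The space of functions $w=f(r)e^{im\phi}$ in $L_2(\RR^2)$ is invariant under $E(t,s)$ and $D$. We identify it unitarily with $L_2(\RR)$ by
$$g(y)=(2\pi/\beta)^{1/2}\,rf(r),\qquad y=\beta\log r.$$
Then $D$ becomes the shift $Sg=g(\cdot+2\pi)$. The dilation invariant operator $\beta r^{-1}\Lambda^{-1}$ becomes a convolution $G_\beta$ with integrable kernel. By \eqref{mellin} and \eqref{stirling} its symbol is
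\begin{equation}\label{symbol}
G_\beta(\xi)=\beta c_m(1-i\beta\xi)=G(\xi)(1+O(1/\beta)),
\end{equation}
uniformly in $\xi\in\RR$. Note that $-\nabla\Theta\cdot R^\perp w=r^{-1}\partial_r\Theta\,\partial_\phi\Lambda^{-1}w$. With $t=1+(\lambda-1)s$, $0\leq s\leq1$, the equation for $g$ is therefore
$$\partial_sg=ipg-(\lambda-1)\Lambda g+Vg,\qquad V=-iqG_\beta.$$
Here we keep the name $\Lambda$ for the transformed operator, and
$$p(s,y)=-(\lambda-1)\frac mrU^\phi,\qquad q(s,y)=-(\lambda-1)\frac m\beta\partial_r\Theta.$$
The evolution family $E_0$ generated by $ip-(\lambda-1)\Lambda$ consists of contractions. In terms of the local wave number $\omega=\beta/r=\beta e^{-y/\beta}$, estimate \eqref{bounds} gives
\begin{equation}\label{pq}
|p|\leq C\kappa,\qquad |q|\leq C\kappa\min\{\omega,1/\omega\}.
\end{equation}
Since $\|qG_\beta\|_{\HS}^2=\frac1{2\pi}\int|q|^2dy\int|G_\beta|^2d\xi$ and $|dy|=\beta\,d\omega/\omega$, it follows that
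\begin{equation}\label{V}
\|V(s)\|\leq C\kappa,\qquad \|V(s)\|_{\HS}^2\leq C\kappa^2\beta.
\end{equation}
By dominated convergence $V\in C([0,1];\HS)$. Thus Lemma \ref{trace} applies to the restriction $M=SE_V(1,0)$ of $\cM$.

\smallskip

\noindent
{\bf (b)} {\em Local limits.} For $\sigma\in\RR$ and an operator $X$ on $L_2(\RR)$ put
$$n(\sigma)=\Big\lfloor\frac{\beta(\log\beta+\sigma)}{2\pi}\Big\rfloor,\qquad X^\sigma=S^{n(\sigma)}XS^{-n(\sigma)}.$$
Fix $\sigma,s,y$, and let $\beta\log r=2\pi n(\sigma)+y$. Then $t\to1$, $r\to\infty$, $\beta/r\to\omega_\sigma:=e^{-\sigma}$, and
$$|re_1-z|^{i\beta}\to e^{iy-i\omega_\sigma z_1},\quad z\in\RR^2.$$
Applying dominated convergence to the convolutions with $\partial_1P_t$ and $P_t$, and using $\gamma_\beta\to i$, we get
$$A^{-1}\partial_r\Theta\to-\omega_\sigma e^{-\omega_\sigma}\sin y,\qquad A^{-1}U^\phi\to-e^{-\omega_\sigma}\sin y.$$
Hence both $p(s,2\pi n(\sigma)+y)$ and $q(s,2\pi n(\sigma)+y)$ converge to
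$$\tau(\sigma)\sin y,\qquad\mbox{where}\quad \tau(\sigma):=2\pi\ell\kappa\,\omega_\sigma e^{-\omega_\sigma}.$$
For $g\in C_c^\infty(\RR)$ the norms $\|\Lambda S^{-n(\sigma)}g\|$ remain bounded, because $\|\Lambda w\|=\|\nabla w\|$ and $\beta/r$ is bounded on the support of the corresponding $w$. So $(e^{-s(\lambda-1)\Lambda})^\sigma\to1$ strongly. Expanding $E_0$ in a Dyson series with respect to $p$, and using \eqref{symbol} and \eqref{pq}, we find that
\begin{equation}\label{strong}
E_0(s,s')^\sigma\to e^{i(s-s')\tau(\sigma)\sin y},\qquad V(s)^\sigma\to-i\tau(\sigma)\sin y\;G
\end{equation}
strongly, where $G$ is the Fourier multiplier with symbol $G(\xi)$.

\smallskip

\noindent
{\bf (c)} {\em The limit of the trace.} We claim that
\begin{equation}\label{szego}
\frac{2\pi}\beta\Tr M\to I(\kappa):=\int_\RR\int_{-1/2}^{1/2}e^{2\pi i\eta}Z_\eta(\tau(\sigma))\,d\eta\,d\sigma.
\end{equation}
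Fix $j\geq2$ and $s_1<\dots<s_j$. The trace of the integrand in \eqref{dyson} equals $\tr(XY)$, with
$$X=V(s_j),\qquad Y=E_0(s_j,s_{j-1})V(s_{j-1})\cdots V(s_1)E_0(s_1,0)SE_0(1,s_j).$$
Let $\chi$ be multiplication by the indicator function of $[0,2\pi)$. The function $n(\sigma)$ takes each integer value on an interval of length $2\pi/\beta$. Consequently
\begin{equation}\label{cells}
\frac{2\pi}\beta\tr(XY)=\int_\RR\tr(\chi X^\sigma\,Y^\sigma\chi)\,d\sigma,\qquad
\int_\RR\|Y^\sigma\chi\|_{\HS}^2\,d\sigma=\frac{2\pi}\beta\|Y\|_{\HS}^2.
\end{equation}
Let $X_\infty^\sigma$, $Y_\infty^\sigma$ be the strong limits given by \eqref{strong}. By (b), \eqref{symbol} and \eqref{pq}, we have $\chi X^\sigma\to\chi X_\infty^\sigma$ in $\HS$ for each $\sigma$, and $\|\chi X^\sigma\|_{\HS}\leq C\kappa e^{-|\sigma|}$. So this convergence holds in the norm of $L_2(\RR;\HS)$.

The operator $Y$ contains at least one factor $V$. By \eqref{V} and \eqref{cells}, $Y^\sigma\chi$ is therefore bounded in $L_2(\RR;\HS)$. It is also uniformly bounded in operator norm, and it converges strongly for each $\sigma$. Testing with rank one operators times indicator functions of bounded intervals, we see that $Y^\sigma\chi\rightharpoonup Y_\infty^\sigma\chi$ in $L_2(\RR;\HS)$. Thus we may pass to the limit in the first identity of \eqref{cells}.

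The limit operators commute with $S$. They decompose into operators on $l_2(\ZZ)$, indexed by $|\eta|\leq1/2$, which act on the sequences $(\hat g(n+\eta))_{n\in\ZZ}$. In this decomposition $S$, $i\sin y$ and $G$ become $e^{2\pi i\eta}$, $J$ and $G_\eta$. For an operator $T$ with fibres $T_\eta$, Parseval's identity gives $\|T\chi\|_{\HS}^2=\int\|T_\eta\|_{\HS}^2\,d\eta$. By polarization,
$$\tr(\chi X_\infty^\sigma Y_\infty^\sigma\chi)=\int_{-1/2}^{1/2}\tr(X_{\infty,\eta}^\sigma Y_{\infty,\eta}^\sigma)\,d\eta.$$
The last integrand is $e^{2\pi i\eta}$ times the trace of the integrand in \eqref{dyson} for the operator $e^{\tau(\sigma)L_\eta}$. It is bounded by $(C\tau(\sigma))^j$, and $\beta^{-1}|\tr(XY)|\leq(C\kappa)^j$ by \eqref{V}. As the simplex in \eqref{dyson} has volume $1/j!$, we may integrate over it and sum over $j\geq2$. This proves \eqref{szego}.

\smallskip

\noindent
{\bf (d)} {\em Conclusion.} We have $\int\tau(\sigma)^2d\sigma\leq C\kappa^2$, and $\tau(\sigma)\geq\kappa$ if $1\leq\omega_\sigma\leq2$. For $\mu_0\kappa\geq1$, Lemma \ref{shear} yields
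$$\Re I(\kappa)\geq\frac{\log2}{12}\,e^{\mu_0\kappa}-C\kappa^2.$$
Suppose that, along some sequence $\beta\to\infty$, $M$ has no eigenvalue of modulus greater than $2$. Then Lemma \ref{trace}, \eqref{V} and \eqref{szego} give $|I(\kappa)|\leq C\kappa^2$. For large $\kappa$ this is impossible.
\end{proof}

\subsection{A compactness lemma}
From now on $\kappa$, $\beta$ are fixed as in Proposition \ref{unstable}, $\theta_0$ satisfies {\bf (D)}, and constants may depend on these.

\begin{lemma}\label{compact}
Let $b>1$, and let $w_n$ solve \eqref{lin} on $[1,b]$ with coefficients $v_n$, $F_n$. Suppose that $v_n\to U$ in $L_\infty((1,b);L_2(B))$ for each ball $B$, that $F_n\to\nabla\Theta$ uniformly, and that $\|w_n(1)\|\leq1$, $w_n(1)\rightharpoonup f$ in $L_2$. Then
$$\limsup_{n\to\infty}\|w_n(b)-E(b,1)f\|\leq1.$$
\end{lemma}

\begin{proof}
By \eqref{energy}, $w_n$ is bounded in $L_\infty(L_2)\cap L_2(H^{1/2})$. By \eqref{lin}, the functions $t\mapsto(w_n(t)|\varphi)$ are uniformly Lipschitz for each $\varphi\in C_c^\infty(\RR^2)$. So every subsequence has a further subsequence converging weakly in $L_2$ at each time. The limit solves \eqref{lin} with coefficients $U$, $\nabla\Theta$. By uniqueness, $w_n(t)\rightharpoonup w(t):=E(t,1)f$ for all $t$.

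Hence also $R^\perp w_n(t)\rightharpoonup R^\perp w(t)$. Together with the bound in $L_2(H^{1/2})$, Rellich's theorem and interpolation give $R^\perp w_n\to R^\perp w$ in $L_2((1,b)\times B)$ for each ball $B$. By \eqref{bounds} and self-similarity, $\nabla\Theta$ tends to $0$ as $|x|\to\infty$, uniformly for $1\leq t\leq b$. Therefore $F_n\cdot R^\perp w_n\to\nabla\Theta\cdot R^\perp w$ in $L_2((1,b)\times\RR^2)$, and the time integrals of the right hand sides of \eqref{energy} converge. Subtracting the integrated identities for $w_n$ and $w$, and using weak lower semicontinuity of the dissipation, we obtain
$$\limsup_{n\to\infty}\|w_n(b)-w(b)\|^2=\limsup_{n\to\infty}\|w_n(b)\|^2-\|w(b)\|^2\leq1-\|f\|^2.\qedhere$$
\end{proof}

\noindent
The case $v_n=U$, $F_n=\nabla\Theta$, $f=0$, $b=\lambda$ shows that the essential norm of $\cM$ on $L_2(\RR^2)$ is at most $1$. Thus the spectrum of $\cM$ in $\{|z|>1\}$ consists of isolated eigenvalues of finite algebraic multiplicity. By Proposition \ref{unstable}, the spectral radius $\varrho$ exceeds $2$. Let $\Pi_+$ be the spectral projection for the eigenvalues of modulus $\varrho$. It is real, nonzero and of finite rank. Put $\Pi_-=1-\Pi_+$ and $c_1=\|\Pi_+\|+\|\Pi_-\|$.

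Choose $2<\varrho_-<\varrho_+<\varrho$ such that the remaining spectrum lies in $\{|z|<\varrho_-\}$. Then fix $N$ so large that, for all $f\in L_2$,
\begin{equation}\label{gap}
\begin{gathered}
\|\cM^N\Pi_+f\|\geq\varrho_+^N\|\Pi_+f\|,\qquad \|\cM^N\Pi_-f\|\leq\varrho_-^N\|\Pi_-f\|,\\
\varrho_+^N-6c_1\geq\varrho_-^N+6c_1.
\end{gathered}
\end{equation}
We set $b=\lambda^N$, and note that $b\leq2^N$.

\subsection{Construction of the solutions}
Let $\theta$ be a solution of the equation in \eqref{sqg} with values in $H^\infty$, on some interval of positive times. The difference $w=\theta-\bar\theta$ solves \eqref{lin} with $v=\bar u+R^\perp w$ and $F=\nabla\bar\theta$. By \eqref{compare} and \eqref{energy},
\begin{equation}\label{gronwall}
\|w(t')\|\leq(t'/t)^{C}\|w(t)\|,\quad t\leq t'.
\end{equation}
Put $W(t)=t\,w(t,t\,\cdot)$, so that $\|W(t)\|=\|w(t)\|$. We claim that there are $\delta>0$ and $t_0\in\lambda^{-\NN}$ such that for every such solution on $[t,bt]$
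\begin{equation}\label{step}
\|W(bt)-\cM^NW(t)\|\leq3\|W(t)\|,\quad\mbox{if } t\in\lambda^\ZZ,\; t\leq t_0,\;\|W(t)\|\leq\delta t.
\end{equation}
If not, there are solutions violating the inequality at times $t^{(n)}\in\lambda^\ZZ$, with $t^{(n)}\to0$ and $0<\delta_n:=\|W(t^{(n)})\|/t^{(n)}\to0$. The functions $w_n(s,x)=\delta_n^{-1}w(t^{(n)}s,t^{(n)}x)$ satisfy $\|w_n(1)\|=1$, and they solve \eqref{lin} on $[1,b]$ with
$$v_n=\bar u(t^{(n)}s,t^{(n)}x)+\delta_nR^\perp w_n,\qquad F_n=t^{(n)}(\nabla\bar\theta)(t^{(n)}s,t^{(n)}x).$$
By \eqref{compare}, \eqref{gronwall} and self-similarity, these coefficients converge as required in Lemma \ref{compact}. We may assume that $w_n(1)$ converges weakly. Applying the lemma to $w_n$ and to $E(\cdot,1)w_n(1)$, we get
$$\limsup_{n\to\infty}\|w_n(b)-E(b,1)w_n(1)\|\leq2.$$
By \eqref{power} this contradicts the choice of $w_n$, and \eqref{step} is proved.

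Suppose now that $\|\Pi_-W(t)\|\leq\|\Pi_+W(t)\|$, in addition to the conditions in \eqref{step}. Then the error in \eqref{step} is at most $6\|\Pi_+W(t)\|$, and \eqref{gap} yields
\begin{equation}\label{cone}
\|\Pi_-W(bt)\|\leq\|\Pi_+W(bt)\|,\qquad \|\Pi_+W(bt)\|\geq2^N\|\Pi_+W(t)\|.
\end{equation}

By density there is a real function $e\in C_c^\infty(\RR^2)$ with $\|\Pi_-e\|<\|\Pi_+e\|$. Let $t_j=b^{-j}t_0$. For $n\in\NN$ and $a\geq0$, consider the solution on $[t_n,\infty)$, given by {\bf (G)}, with
\begin{equation}\label{seed}
\theta(t_n)=\bar\theta(t_n)+a\,t_n^{-1}e(\cdot/t_n),\quad\mbox{that is,}\quad W(t_n)=ae.
\end{equation}
The energy estimate for the difference of two smooth solutions shows that $W(t_j)\in L_2$ depends continuously on $a$. The function $a\mapsto\max_{0\leq j\leq n}\|W(t_j)\|/t_j$ vanishes at $0$ and is unbounded. Let $a^*$ be the first point at which it equals $\delta$. For $a\leq a^*$ we may iterate \eqref{cone}, to obtain
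\begin{equation}\label{backward}
\|W(t_j)\|\leq2\cdot2^{-Nj}\|\Pi_+W(t_0)\|,\quad 0\leq j\leq n.
\end{equation}
As $2^{-Nj}\leq t_j/t_0$, this implies $\|\Pi_+W(t_0)\|\geq\delta t_0/2$ for $a=a^*$. So for each $\varepsilon\in(0,\delta t_0/2]$ there is $a_n\in(0,a^*]$ for which
\begin{equation}\label{label}
\|\Pi_+W(t_0)\|=\varepsilon.
\end{equation}
We denote the corresponding solution by $\theta_n$, and write now $w_n=\theta_n-\bar\theta$. Let $\nu=\beta/10\geq2$. Since $2\pi/10<\log2$, we have $2^{-Nj}\leq(t_j/t_0)^\nu$. Hence \eqref{gronwall} and \eqref{backward} give
\begin{equation}\label{L2}
\|w_n(t)\|\leq C\varepsilon t^\nu,\quad t_n\leq t\leq t_0,
\end{equation}
with $C$ independent of $n$ and $\varepsilon$.

For the derivatives we use the scale invariant weighted norms
$$y_s(t)=t^{s-1}\|\Lambda^sw_n(t)\|.$$
Sobolev's embedding gives $t\|\nabla w_n\|_{L_\infty}+t\|\nabla R^\perp w_n\|_{L_\infty}\leq C(y_0+y_3)$. We apply the usual $H^k$ energy estimate, with the commutator inequality \cite[Section 3.2]{MaBe02} for the quadratic term, and Leibniz' rule and \eqref{compare} for the linear terms. For integers $k\geq3$ it yields
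$$\frac t2\frac{d}{dt}y_k^2+y_{k+1/2}^2\leq C_k(1+y_0+y_3)(y_0^2+y_k^2).$$
By interpolation, $2C_ky_k^2\leq y_{k+1/2}^2+C_k'y_0^2$. Therefore $t\frac{d}{dt}y_k^2\leq C_k''y_0^2$, as long as $y_0+y_3\leq1$. By \eqref{seed} and \eqref{L2} we have $y_0(t)\leq C\varepsilon t^{\nu-1}$ and $y_k(t_n)\leq C_k\varepsilon t_n^{\nu-1}$. Integration gives, with new constants,
\begin{equation}\label{Hk}
y_k(t)\leq C_k\varepsilon t^{\nu-1}.
\end{equation}
If $\varepsilon\leq\varepsilon_0$, with $\varepsilon_0>0$ small and independent of $n$, this implies $y_0+y_3\leq1/2$. By continuity, \eqref{Hk} then holds on all of $[t_n,t_0]$, and by interpolation it holds for all $k\in\NN_0$.

Thus $\theta_n$ and $\partial_t\theta_n$ are bounded in every $H^k$, locally uniformly in $(0,t_0]$. A subsequence converges, weakly in $H^k$ at each time and locally uniformly with all spatial derivatives, to a solution $\theta^\varepsilon\in C^\infty((0,t_0];H^\infty)$. We continue it to all $t>0$ by {\bf (G)}. Estimate \eqref{Hk} gives \eqref{contact}. In particular $\theta^\varepsilon(t)\to\theta_0$ in $L_2$ as $t\to0$, so $\theta^\varepsilon$ is a regular solution. By \eqref{contact} we also have $\|\theta^\varepsilon(t)-\bar\theta(t)\|_{L_\infty}\leq Ct^{\nu-1}\to0$, and the maximum principle yields $\|\theta^\varepsilon(t)\|_{L_\infty}\leq\|\theta_0\|_{L_\infty}$. Finally, $\Pi_+$ has finite rank, so \eqref{label} persists in the weak limit. Hence the solutions $\theta^\varepsilon$ differ from each other and from $\theta^0=\bar\theta$. This completes the proof of Theorem \ref{main}. \qed

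\section{Application to Sobolev and Besov Spaces}
A function satisfying {\bf (D)} obeys $|\nabla^2\theta_0(x)|\leq C|x|^{-2}$. Its second differences with step $h$ are therefore bounded by $C\min\{1,|h|^2|x|^{-2}\}$, and their $L_p$-norms by $C|h|^{2/p}$, $2\leq p\leq\infty$. Thus
$$\theta_0\in B^{2/p}_{p\infty}(\RR^2),\quad 2\leq p\leq\infty,\qquad\mbox{and}\qquad \theta_0\in H^s(\RR^2),\quad s<1.$$
The semigroup $e^{-t\Lambda}$ is bounded on the former spaces and strongly continuous on the latter. By \eqref{contact}, $\theta^\varepsilon-\bar\theta$ belongs to $C([0,\infty);H^1)$, and $H^1$ embeds into all of these spaces. This proves the following statement.

\begin{corollary}\label{besov}
There is a bounded, compactly supported initial value for which \eqref{sqg} has a continuum of regular solutions in
$$L_\infty((0,\infty)\times\RR^2)\cap C([0,\infty);H^s)\cap L_{\infty,loc}([0,\infty);B^{2/p}_{p\infty}),$$
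simultaneously for all $s<1$ and $2\leq p\leq\infty$.
\end{corollary}

\noindent
The construction also shows that smooth solutions admit no stability estimate which depends only on the Lebesgue norms of the data, even if the difference of the data is measured in a Sobolev norm of high order.

\begin{corollary}
For each $k\in\NN$ there are $T,c>0$ and sequences $f_n,g_n\in H^\infty$, bounded in $L_1\cap L_\infty$ and convergent in $H^s$ for all $s<1$, such that the corresponding solutions of \eqref{sqg} satisfy
$$\|f_n-g_n\|_{H^k}\to0,\qquad \|\theta(T;f_n)-\theta(T;g_n)\|\geq c.$$
In particular, for $s<1$ the map $f\mapsto\theta(T;f)$ has no continuous extension from $H^s$ to $L_2$.
\end{corollary}

\begin{proof}
Take $\beta>10k$ in Theorem \ref{main}, fix $\varepsilon=\varepsilon_0$, and put $f_n=\bar\theta(t_n)$, $g_n=\theta_n(t_n)$, $T=t_0/2$. By \eqref{seed} and \eqref{L2}, $f_n-g_n\to0$ in $H^k\cap L_1\cap L_\infty$, and $f_n\to\theta_0$ in $H^s$. The difference of the two solutions at time $T$ is $w_n(T+t_n)$. For large $n$, \eqref{gronwall} and \eqref{label} give
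$$\|w_n(T+t_n)\|\geq2^{-C}\|w_n(t_0)\|\geq2^{-C}\varepsilon_0/\|\Pi_+\|.\qedhere$$
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
\item By Corollary \ref{besov}, the exponent $s=1$ in the well-posedness results \cite{DoDu08,Miu06} cannot be lowered, even for bounded data. For large data in the critical spaces $B^{2/p}_{pq}$, the condition $q<\infty$ cannot be dropped.
\item The proof gives no numerical value for $\beta_0(\kappa)$, and it uses the oscillation of $\theta_0$ at the origin. It does not decide whether uniqueness holds for large data with only jump discontinuities, such as patches.
\end{enumerate}
\end{remark}

\end{document}
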